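\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\cR{{\cal R}}
\def\cQ{{\cal Q}}
\def\cT{{\cal T}}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{dif}{Definition}[section]

\begin{document}

\centerline{\bf DEGENERATE SELF-SIMILARITY AND THE CONTINUOUS PART}
\centerline{\bf OF THE SPECTRUM OF LARGE RANDOM TREES}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let ${\sf T}_n$ be a random tree with $n$ vertices, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of its adjacency matrix. For the standard models of random trees the measures
\[
\mu_n=\frac1n\sum_{j=1}^n\delta_{\lambda_j}
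\]
converge to a non-random probability measure $\mu$. Write $\mu=\mu_{pp}+\mu_c$, where $\mu_{pp}$ is purely atomic and $\mu_c$ has no atoms. The problem is to decide whether the \textbf{continuous part} $\mu_c$ is non-zero. The basic case is the \textbf{uniform tree}, chosen with equal probabilities among the $n^{n-2}$ labelled trees.

Much is known about the atoms. Bauer and Golinelli \cite{BG} found the mass at zero for the uniform tree. Bhamidi, Evans and Sen \cite{BES} proved the existence of $\mu$ for a wide class of models. They also showed that the atoms are dense in $\R$ for uniform, recursive and preferential attachment trees. By a theorem of Salez \cite{S1}, the atoms in the uniform case are exactly the totally real algebraic integers. A general formula for the mass of an atom was given in \cite{S2}.

The main result on the continuous part is due to Bordenave, Sen and Vir\'ag \cite{BSV}. They proved that the mean spectral measure of a unimodular random tree has such a part if the tree carries an invariant family of disjoint doubly infinite paths of positive density. This covers supercritical Poisson Galton--Watson trees. However, the local limits of the three models above have only \textbf{one end}, and so contain no doubly infinite path. For such trees the mean spectral measure can be purely atomic, as it is for the canopy tree \cite{AW}. For the uniform tree, whose limit is called the Poisson skeleton tree, the question was left open in \cite{BES} and \cite{BSV}; see also \cite{Bo}. We know of no earlier answer to it.

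We prove that $\mu_c\ne0$ for uniform, recursive and linear preferential attachment trees. In all three cases $\mu_c$ gives positive mass to every interval. For a conditioned critical Galton--Watson tree with offspring variable $\xi$, we prove that $\mu_c$ and $\mu$ have the same support provided $\E\,\xi\ln(1+\xi)<\infty$. An example shows that this condition cannot simply be dropped. We also show that the uniform tree has $(\gamma+o(1))n$ distinct eigenvalues, where $\gamma=\mu_c(\R)>0$. The classical bound by the diameter gives only the order $\sqrt n$. We do not decide whether $\mu_c$ is absolutely continuous.

The scheme of the proof comes from the work of Nazarov and Sheipak \cite{NS} on differential operators with \textbf{degenerate self-similar} weights. Exactly one piece of such a weight is a copy of the whole, and the other pieces are finite-dimensional. They eliminate these pieces by a Schur complement and count the eigenvalues up to a defect. Then they take $M$ steps of the similarity at once. This multiplies the number of new eigenvalues by $M$ and makes the defect negligible.

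A tree with one end has the same structure: one branch at each vertex is infinite, and the others are finite. We eliminate the finite branches by a Schur complement and place $M$ steps of a fixed substitution at the root. These steps produce spectral mass of order $M$ in a given interval. The defect is now the part of this mass that falls on the atoms of $\mu$, and the main new point is that it is $o(M)$.

Section 2 collects the facts about trees with one end that we need. Section 3 contains a general criterion for the existence of a continuous part. In Section 4 it is applied to particular models. The Appendix (Section 5) gives an estimate for random continued fractions that is used to check the criterion.

Throughout, $|T|$ is the number of vertices of $T$, $A_T$ is its adjacency operator, and $\delta_v$ is the indicator of a vertex $v$. We put $\widehat\R=\R\cup\{\infty\}$. The letter $c$ stands for positive constants whose values may change.

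For a real random variable $Y$ let $\cQ(Y)=\sup_x\PP\{|Y-x|\le1\}$. We use Esseen's form \cite{Es} of the Kolmogorov--Rogozin inequality: if $X_1,\dots,X_N$ are independent and $X_i'$ is an independent copy of $X_i$, then
\begin{equation}\label{KR}
\cQ(X_1+\dots+X_N)\le c\Big(\sum_i\E\min\{1,(X_i-X_i')^2\}\Big)^{-1/2}
\end{equation}
with an absolute constant $c$. If $Y$ is compound Poisson with L\'evy measure $\Pi$, we can split it into $N$ identically distributed parts and let $N\to\infty$. This gives
\begin{equation}\label{KRP}
\cQ(Y)\le c\Big(\int\min\{1,x^2\}\,\Pi(dx)\Big)^{-1/2}.
\end{equation}

\section{Trees with one end}

For a finite tree $T$ with root $r$ put
\[
g_T(z)=\big((z-A_T)^{-1}\delta_r,\delta_r\big).
\]
The poles of this rational function are real and simple, with positive residues. Their set $\cR(T)$ consists of the eigenvalues that have an eigenvector not vanishing at $r$.

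By a \textbf{forest} $B$ we mean a finite, possibly empty, collection of finite rooted trees. Let $g_B$ be the sum of the functions $g_T$ over its components, and let $\cR(B)$ be the union of the sets $\cR(T)$. Residues cannot cancel, so $\cR(B)$ is the set of poles of $g_B$. Clearly $|\cR(B)|\le|B|$. If $B$ is obtained from $T$ by deleting the root, the Schur complement formula reads
\begin{equation}\label{schur}
g_T(z)=\frac1{z-g_B(z)}=\frac{\det(z-A_B)}{\det(z-A_T)}.
\end{equation}

\begin{lem}\label{elim}
Let a finite tree $T$ with root $r$ be joined to the rest of a graph by a single edge $rv$. Let $\psi$ satisfy the eigenvalue equation of this graph, with $\lambda\in\R$, at all vertices of $T$. If $\lambda\in\cR(T)$, then $\psi(v)=0$. Otherwise $\psi(r)=g_T(\lambda)\psi(v)$.
\end{lem}

\begin{proof}
We have $(\lambda-A_T)\psi|_T=\psi(v)\delta_r$. In the first case, take the scalar product with an eigenvector that does not vanish at $r$. In the second case, $\delta_r$ is orthogonal to $\ker(\lambda-A_T)$. Invert $\lambda-A_T$ on the orthogonal complement of this kernel and take the scalar product with $\delta_r$.
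\end{proof}

\begin{dif}\label{oneend}
Let $T_0$ be a finite tree with root $o=v_0$, and let $B_1,B_2,\dots$ be forests. Add an infinite path $v_0,v_1,v_2,\dots$, and for $j\ge1$ join $v_j$ to the roots of all components of $B_j$. We call the result the \textbf{tree with one end} $(T_0;B_1,B_2,\dots)$. Its finite part cut off by the edge $v_jv_{j+1}$, rooted at $v_j$, is denoted by $T_j$.
\end{dif}

The adjacency operator of this tree is a direct sum of finite matrices plus the bounded adjacency operator of the path. Hence it is essentially self-adjoint on finitely supported functions. We denote its closure by $A$ and the spectral measure of a vector $e$ by $\nu_e$. We write $\nu_o$ for $\nu_{\delta_o}$.

\begin{rem}
Suppose that the forests $B_j$ are independent and identically distributed. Consider the tree formed by $v_1,v_2,\dots$ and these forests. Deleting $v_1$ splits it into finite pieces and exactly one copy, in distribution, of itself. This is the analogue of degenerate self-similarity in the sense of \cite{NS}.
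\end{rem}

For a vertex $v$ of a finite rooted tree $T$, let $T^v$ be the subtree formed by $v$ and its descendants.

\begin{dif}\label{conv}
Random rooted trees ${\sf T}_n$ with $n$ vertices \textbf{converge} to a random tree $(T_0;B_1,B_2,\dots)$ if the following two conditions hold.
\begin{enumerate}
\item For every finite rooted tree $T$, the proportion of vertices $v$ with ${\sf T}_n^v$ isomorphic to $T$ tends in probability to $\PP\{T_0=T\}$.
\item For every radius, the ball around a uniformly chosen vertex of ${\sf T}_n$ converges in distribution to the ball around $o$.
\end{enumerate}
\end{dif}

The next lemma is essentially known, see \cite{BES}, \cite{Bo}, \cite{S2}. We include a short proof.

\begin{lem}\label{limit}
Under the conditions of Definition \ref{conv}, the distribution functions of $\mu_n$ converge uniformly, in probability, to that of $\mu=\E\nu_o$. Moreover,
\begin{equation}\label{atom}
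\mu(\{\lambda\})=\PP\{g_{T_0}(\lambda)=\infty\}-\PP\{g_{T_0}(\lambda)=0\}.
\end{equation}
\end{lem}

\begin{proof}
Let ${\cal N}_T(\lambda)$ be the number of eigenvalues of $A_T$ not exceeding $\lambda$. Put $\eta_T={\cal N}_T-{\cal N}_B$, with $B$ as in (\ref{schur}). By interlacing, $\eta_T$ takes only the values $0$ and $1$. By induction, ${\cal N}_T=\sum_v\eta_{T^v}$.

There are countably many finite rooted trees, so condition 1 gives convergence in total variation, in probability. Therefore $n^{-1}{\cal N}_{{\sf T}_n}\to\E\eta_{T_0}$ uniformly, in probability.

The measure $\E\mu_n$ is the mean spectral measure at a uniformly chosen vertex. By condition 2 and Skorokhod's theorem, we can couple and label the trees so that their adjacency operators converge on finitely supported functions. These form a core for $A$. Thus we have strong resolvent convergence, and $\E\mu_n\to\E\nu_o$ weakly. This identifies the limit.

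Finally, by (\ref{schur}) the function $\eta_T$ jumps by $+1$ at the poles of $g_T$, by $-1$ at its zeros, and nowhere else. This proves (\ref{atom}).
\end{proof}

\section{Continuous part of the mean spectral measure of a tree with one end}

In this section $B_1,B_2,\dots$ are independent random forests. They need not be identically distributed. For $\lambda\in\R$ put
\[
Y_j=Y_j(\lambda)=\lambda-\sum_Tg_T(\lambda),\qquad F_j(x)=\frac1{Y_j-x},
\]
where the sum runs over the components $T$ of $B_j$ with $\lambda\notin\cR(T)$. Thus $Y_j$ is always finite, and $F_j$ is a bijection of $\widehat\R$.

Let ${\cal E}_j(\lambda)$ be the event that $\lambda\notin\cR(B_1)\cup\dots\cup\cR(B_j)$. On this event (\ref{schur}) gives
\begin{equation}\label{cf}
g_{T_j}(\lambda)=F_j\circ\dots\circ F_1\big(g_{T_0}(\lambda)\big).
\end{equation}
Given an interval $I$, we set $Q_0=1$ and
\[
Q_j=\sup_{\lambda\in I}\ \sup_{x,y\in\widehat\R}\ \PP\{F_j\circ\dots\circ F_1(x)=y\},\qquad j\ge1.
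\]
These numbers do not depend on $T_0$.

Let $T^{(k,M)}$ be the complete $k$-ary tree with $M$ levels. So $T^{(k,1)}$ is a single vertex, and $T^{(k,M+1)}$ consists of a root joined to $k$ copies of $T^{(k,M)}$.

\begin{tm}\label{main}
Let $k\in\mathbb N$, and let $I\subset(-2\sqrt k,2\sqrt k)$ be a non-empty open interval. Assume that
\begin{equation}\label{cond}
\lim_{j\to\infty}Q_j=0,\qquad \sum_{j=0}^\infty\E\min\{1,Q_j|B_{j+1}|\}<\infty.
\end{equation}
Then for all sufficiently large $M$ the tree $(T^{(k,M)};B_1,B_2,\dots)$ satisfies
\[
\E\nu_o(I\setminus\Lambda)>0
\]
for every non-random countable set $\Lambda$.
\end{tm}

\begin{proof}
Number the levels of $T_0=T^{(k,M)}$ from the leaves to the root. Let $e_1,\dots,e_M=\delta_o$ be their normalized indicators, and put $e_0=0$. Then
\begin{equation}\label{jacobi}
Ae_i=\sqrt k\,(e_{i-1}+e_{i+1})\quad(1\le i<M),\qquad Ae_M=\sqrt k\,e_{M-1}+\delta_{v_1}.
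\end{equation}
Hence $e_i=U_i(A)e_1$, where $U_i$ is a non-random polynomial of degree $i-1$ and $U_1=1$. The same relations $e_i=U_i(A_{T_j})e_1$ hold in each finite tree $T_j$.

Consider the measure
\[
\sigma=\nu_{e_1}+\dots+\nu_{e_M}
\]
of total mass $M$. Let $\sigma_j$ be the corresponding measure for $A_{T_j}$.\medskip

We first bound $\sigma(I)$ from below. Let $\omega$ be the arcsine law on $[-2\sqrt k,2\sqrt k]$. It is the spectral measure of a basis vector for the two-sided Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt k$.

Write $I=(a,b)$. Let $p$ be a real polynomial that is uniformly close on $[-2\sqrt k,2\sqrt k]$ to a non-zero continuous function supported in $I$. Then a suitable positive multiple $h$ of $(b-\lambda)(\lambda-a)p^2(\lambda)$ satisfies
\[
h\le1\ \text{ on }I,\qquad h\le0\ \text{ on }\R\setminus I,\qquad c_0:=\int h\,d\omega>0.
\]
Let $r=\deg h$. For $r<i\le M-r$, relations (\ref{jacobi}) give $\nu_{e_i}(I)\ge(h(A)e_i,e_i)=c_0$. Thus, whatever the forests are,
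\begin{equation}\label{gain}
\sigma(I)\ge c_0(M-2r).
\end{equation}

Next we estimate the defect.

\begin{lem}\label{defect}
For every non-random countable set $\Lambda\subset I$,
\begin{equation}\label{loss}
\E\sigma(\Lambda)\le\Delta(M):=\sum_{j=0}^\infty\E\min\{M,Q_j|B_{j+1}|\}.
\end{equation}
\end{lem}

\begin{proof}
Fix $\lambda\in I$, and let $P_\lambda$ be the orthogonal projection onto $\ker(\lambda-A)$. Suppose that $\sigma(\{\lambda\})>0$. Since $P_\lambda e_i=U_i(\lambda)P_\lambda e_1$, all these vectors are multiples of the unit eigenvector $\psi=P_\lambda e_1/\|P_\lambda e_1\|$. By Bessel's inequality,
\begin{equation}\label{one}
\sigma(\{\lambda\})=\sum_{i=1}^M|(\psi,e_i)|^2\le1.
\end{equation}
In the same way $\sigma_j(\{\lambda\})\le1$ for all $j$.

Put $y_i=\psi(v_i)$. On the event ${\cal E}_j(\lambda)$, Lemma \ref{elim} applied to the components of $B_1,\dots,B_j$ gives
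\begin{equation}\label{rec}
y_{i-1}+y_{i+1}=Y_iy_i,\qquad 1\le i\le j.
\end{equation}
On this event we also have
\begin{equation}\label{nonzero}
(y_j,y_{j+1})\ne(0,0).
\end{equation}
Indeed, otherwise (\ref{rec}) would give $y_0=y_1=0$. Then (\ref{jacobi}) would give $(\psi,e_i)=0$ for $i=M,M-1,\dots,1$. But $(\psi,e_1)=\|P_\lambda e_1\|>0$.\smallskip

{\bf 1}. Suppose that $\lambda$ lies in none of the sets $\cR(B_i)$. Then $(y_i)$ is a square summable solution of (\ref{rec}) for all $i\ge1$. Lemma \ref{elim} for the tree $T_j$, together with (\ref{nonzero}), shows that $y_j/y_{j+1}=g_{T_j}(\lambda)$ in $\widehat\R$.

Now fix $B_{j+1},B_{j+2},\dots$ and consider the equations $y_{i-1}+y_{i+1}=Y_iy_i$ for $i>j$. The Wronskian of two square summable solutions is constant and tends to zero, so they are proportional. Thus at most one value of $y_j/y_{j+1}$ is possible. By (\ref{cf}) and independence, the probability that this case occurs with $\sigma(\{\lambda\})>0$ is at most $Q_j$. Since $j$ is arbitrary, this probability is zero.\smallskip

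{\bf 2}. Otherwise, let $j\ge0$ be the least index with $\lambda\in\cR(B_{j+1})$. Lemma \ref{elim} gives $y_{j+1}=0$. Hence $\psi|_{T_j}$ is an eigenvector of $A_{T_j}$ of norm at most one, and (\ref{one}) implies $\sigma(\{\lambda\})\le\sigma_j(\{\lambda\})$. By (\ref{nonzero}) we have $y_j\ne0$, so $\lambda\in\cR(T_j)$.\smallskip

For $\lambda\in I$, define $w_j(\lambda)=\sigma_j(\{\lambda\})$ if ${\cal E}_j(\lambda)$ occurs and $\lambda\in\cR(T_j)$, and $w_j(\lambda)=0$ otherwise. Since $\Lambda$ is countable, the two cases show that almost surely
\begin{equation}\label{sum}
\sigma(\Lambda)\le\sum_{j=0}^\infty\ \sum_{\lambda\in I\cap\cR(B_{j+1})}w_j(\lambda).
\end{equation}

The function $w_j$ depends only on $B_1,\dots,B_j$. It satisfies
\[
\sum_{\lambda\in I}w_j(\lambda)\le M,\qquad \E w_j(\lambda)\le Q_j\quad(\lambda\in I).
\]
The first bound holds because $\sigma_j$ has mass $M$. The second holds because $w_j\le1$, and $w_j(\lambda)\ne0$ forces the right-hand side of (\ref{cf}) to equal $\infty$.

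The forest $B_{j+1}$ is independent of $w_j$ and has at most $|B_{j+1}|$ poles. So, given $B_{j+1}$, the inner sum in (\ref{sum}) has conditional expectation at most $\min\{M,Q_j|B_{j+1}|\}$. This proves (\ref{loss}).
\end{proof}

Now we let the number of steps grow. By (\ref{cond}) and dominated convergence,
\[
\frac{\Delta(M)}M=\sum_{j=0}^\infty\E\min\Big\{1,\frac{Q_j|B_{j+1}|}M\Big\}\to0,\qquad M\to\infty.
\]
Hence, for all large $M$ and every countable $\Lambda$, estimates (\ref{gain}) and (\ref{loss}) give
\[
\E\sigma(I\setminus\Lambda)\ge c_0(M-2r)-\Delta(M)>0.
\]

It remains to pass from $\sigma$ to $\nu_o$. We may enlarge $\Lambda$ so that it contains the zeros of $U_M$. We have $d\sigma=\sum_iU_i^2\,d\nu_{e_1}$ and $d\nu_o=U_M^2\,d\nu_{e_1}$. So outside $\Lambda$ these two measures have the same null sets, and $\E\nu_o(I\setminus\Lambda)>0$.
\end{proof}

\section{Spectra of large random trees. Examples}

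Let $\xi$ be a random variable with values in $\{0,1,2,\dots\}$ such that
\begin{equation}\label{crit}
\E\xi=1,\qquad \PP\{\xi=1\}<1.
\end{equation}
Let $\cT$ be the Galton--Watson tree with offspring variable $\xi$. Let ${\sf T}_n$ be $\cT$ conditioned on $|\cT|=n$, where $n$ runs over the values of positive probability. This class contains\\
1) uniform labelled trees ($\xi$ is Poisson);\\
2) uniform plane trees ($\xi$ is geometric);\\
3) uniform $k$-ary trees ($\xi$ is binomial);\\
4) critical trees with $\xi$ in the domain of attraction of a stable law of index in $(1,2]$.\medskip

Define $\widehat\xi$ by $\PP\{\widehat\xi=k\}=k\,\PP\{\xi=k\}$.

\begin{prop}\label{aldous}
(\cite{Al}; for infinite variance see \cite{J1}, \cite{St}.) Under condition (\ref{crit}), the trees ${\sf T}_n$ converge in the sense of Definition \ref{conv}. In the limit tree, $T_0,B_1,B_2,\dots$ are independent, $T_0$ is distributed as $\cT$, and each $B_j$ is distributed as a collection of $\widehat\xi-1$ independent copies of $\cT$.
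\end{prop}

Let $S_n$ be a sum of $n$ independent copies of $\xi$, and let $\cT_1,\cT_2,\dots$ be independent copies of $\cT$. The Otter--Dwass formula (see \cite{J1}) and (\ref{KR}) give
\begin{equation}\label{dwass}
\PP\{|\cT_1|+\dots+|\cT_d|=n\}=\frac dn\,\PP\{S_n=n-d\}\le c\,d\,n^{-3/2}.
\end{equation}

\begin{tm}\label{GW}
Let $\xi$ satisfy (\ref{crit}) and $\E\,\xi\ln(1+\xi)<\infty$. Put $D=\sup\{k:\PP\{\xi=k\}>0\}$. Then
\[
\operatorname{supp}\mu_c=\operatorname{supp}\mu=[-2\sqrt D,2\sqrt D],
\]
where the right-hand side means $\R$ if $D=\infty$. In particular, $\mu_c\ne0$ for all the models 1)--4). For the uniform tree, $\mu_c(I)>0$ for every non-empty open interval $I$.
\end{tm}

\begin{proof}
All degrees in the limit tree are at most $D+1$, so $\|A\|\le2\sqrt D$. It is therefore enough to prove $\mu_c(I)>0$ in the following situation: $k\ge2$, $\PP\{\xi=k\}>0$, and $I\subset(-2\sqrt k,2\sqrt k)$ is a non-empty open interval that avoids $0$ and $\pm\sqrt k$.

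By (\ref{crit}), $\PP\{\xi=0\}>0$. So with positive probability $B_j$ consists of $k-1$ single vertices. Also with positive probability, it consists of $k-2$ single vertices and a star with $k$ leaves, rooted at its centre. For $\lambda\in I$ the corresponding values of $Y_j$ differ by
\[
\Big|\frac\lambda{\lambda^2-k}-\frac1\lambda\Big|=\frac k{|\lambda(\lambda^2-k)|}\ge\frac1{6\sqrt k}.
\]
Part {\bf 2} of Lemma \ref{gap} now gives $Q_j\le c\,\theta^j$ with some $\theta<1$.

By (\ref{dwass}), $\E|\cT|^{1/4}<\infty$. Hence $\E(|B_1|^{1/4}\mid\widehat\xi)\le c\,\widehat\xi$, and Jensen's inequality gives
\[
\E\ln(1+|B_1|)\le4\,\E\ln(1+c\,\widehat\xi)<\infty.
\]
Since $\sum_j\min\{1,\theta^jx\}\le c\,(1+\ln(1+x))$ for $x\ge0$, condition (\ref{cond}) holds.

Apply Theorem \ref{main}, taking for $\Lambda$ the set of atoms of $\mu$. The event $T_0=T^{(k,M)}$ has positive probability and is independent of the forests. Therefore $\mu_c(I)=\E\nu_o(I\setminus\Lambda)>0$.
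\end{proof}

The continuous part has a direct meaning for finite trees.

\begin{prop}\label{distinct}
Let $\xi$ satisfy (\ref{crit}) and $\E\xi^2<\infty$. Then both the number of distinct eigenvalues of ${\sf T}_n$ and the number of its simple eigenvalues, divided by $n$, tend in probability to $\gamma=\mu_c(\R)>0$.
\end{prop}

\begin{proof}
For a finite rooted tree $T$, let $B$ be the forest left after deleting the root. Let $k_\lambda(T)$ be the number of components of $B$ that have a pole at $\lambda$, and put
\[
f(T)=\sum_\lambda(k_\lambda(T)-1)_+.
\]
The function $z-g_B(z)$ increases from $-\infty$ to $+\infty$ on each component of $\R\setminus\cR(B)$. So $|\cR(T)|=1+|\cR(B)|$, and by induction
\begin{equation}\label{poles}
|\cR(T)|=|T|-\sum_vf(T^v).
\end{equation}

Since $\E\xi=1$, we have $\PP\{\lambda\in\cR(\cT)\}=\E k_\lambda(\cT)$. Also, $g_\cT(\lambda)=0$ exactly when $k_\lambda(\cT)\ge1$. Thus (\ref{atom}) becomes $\mu(\{\lambda\})=\E(k_\lambda(\cT)-1)_+$. Summing over $\lambda$, we get
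\[
\sum_{m=1}^\infty a_m=1-\gamma,\qquad\text{where}\quad a_m=\E\big(f(\cT);\,|\cT|=m\big).
\]

The number $f(T)$ does not exceed the total size of the components of $B$ other than one largest component. Each of these has at most $(|T|-1)/2$ vertices. Hence, by (\ref{dwass}),
\[
a_m\le\sum_{l\le(m-1)/2}l\,\PP\{|\cT|=l\}\sum_{d\ge2}d\,\PP\{\xi=d\}\,\frac{c\,d}{m^{3/2}}\le\frac cm.
\]

The cycle lemma gives the following standard identity (see \cite{J2}):
\[
\frac1n\,\E\sum_vf({\sf T}_n^v)=\sum_{m\le n}a_m\rho_{n,m},\qquad
\rho_{n,m}=\frac{\PP\{S_{n-m}=n-m\}}{\PP\{S_n=n-1\}}.
\]
By the local limit theorem, $\rho_{n,m}\le c\sqrt{n/(n-m+1)}$, and $\rho_{n,m}\to1$ for each fixed $m$ with $a_m\ne0$. Let $0<\ep<1/2$. The sum over $m\le(1-\ep)n$ tends to $1-\gamma$ by dominated convergence. The remaining sum is at most $c\sqrt\ep$ for large $n$, because $a_m\le c/m$. So (\ref{poles}) yields $\E|\cR({\sf T}_n)|/n\to\gamma$.

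Let $d_n$ be the number of distinct eigenvalues. Since $d_n\ge|\cR({\sf T}_n)|$, we have $\liminf\E d_n/n\ge\gamma$. Take a finite set $\Lambda$ with $\mu(\Lambda)>1-\gamma-\ep$. By Lemma \ref{limit}, with probability tending to one at most $(\gamma+\ep)n$ eigenvalues, counted with multiplicity, lie outside $\Lambda$. In that case $d_n\le(\gamma+\ep)n+|\Lambda|$. As $d_n\le n$ and $\ep$ is arbitrary, these bounds give $d_n/n\to\gamma$ in probability.

On the same event, the number of simple eigenvalues lies between $2(d_n-|\Lambda|)-(\gamma+\ep)n$ and $d_n$. This gives the second assertion. The inequality $\gamma>0$ is contained in Theorem \ref{GW}.
\end{proof}

Some restriction on the tail of $\xi$ is needed in Theorem \ref{GW}. The following example uses eigenvectors produced by symmetry, as in the canopy tree \cite{AW}.

\begin{prop}
There is a variable $\xi$ satisfying (\ref{crit}) for which $\mu$ is purely atomic.
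\end{prop}

\begin{proof}
Let $\PP\{\xi=n_i\}=2^{-i}/n_i$ for $i\ge1$, where $2=n_1<n_2<\dots$. Put the remaining mass, which is at least $1/2$, at zero. Then $\E\xi=1$ and $\PP\{\widehat\xi=n_i\}=2^{-i}$. We choose the numbers $n_i$ by induction.

Suppose that $n_1,\dots,n_i$ are given. Let $j\ge0$ be the first index for which $B_{j+1}$ has at least $n_i$ components. In $T_j$, delete the descendants of every vertex that has more than $n_i$ children. The law of the resulting tree $T'$ depends only on $n_1,\dots,n_i$. Choose $s$ with $\PP\{|T'|>s\}\le1/i$.

Given $T'$, each of its leaves has lost descendants with probability at most $2/n_{i+1}$. So with probability at least $1-1/i-2s/n_{i+1}$, the tree $T_j$ has at most $s$ vertices, each with $0,n_1,\dots,n_{i-1}$ or $n_i$ children. The tree $\cT$ takes each such value with probability at least $(2^{-i}/n_i)^s$.

The forest $B_{j+1}$ is independent of $T_j$ and consists of at least $n_{i+1}-1$ independent copies of $\cT$. We can therefore take $n_{i+1}$ so large that, with probability at least $1-2/i$, it contains $i$ copies of $T_j$. This bound holds for all later choices of $n_{i+2},n_{i+3},\dots$.

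On this event, consider the functions supported on $T_j$ and these $i$ copies whose $i+1$ restrictions add up to zero. They form a finite-dimensional invariant subspace of $A$. The eigenvalues of $A$ on it are those of $A_{T_j}$, so they are algebraic. The squared distance from $\delta_o$ to this subspace is $1/(i+1)$.

Hence $\mu$ gives the transcendental numbers mass at most $3/i$. This holds for every $i$, so $\mu$ is carried by a countable set.
\end{proof}

We turn to trees that grow by adding one vertex at a time:\\
5) the random recursive tree, where the parent of the new vertex is chosen uniformly;\\
6) the linear preferential attachment tree with parameter $\beta>0$, where a vertex with $l$ children is chosen with probability proportional to $\beta+l$.\medskip

Consider the branching process in which an individual with $l$ children gives birth at rate $1$ in case 5), and at rate $\beta+l$ in case 6). Let $G_t$ be its family tree at time $t$. Put $\alpha=1$ in case 5) and $\alpha=\beta+1$ in case 6). Then $\E|G_t|\le e^{\alpha t}$.

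Both models converge in the sense of Definition \ref{conv}, see \cite{Al}, \cite{BES}, \cite[Sec.~5]{HJ}. The limit tree is described as follows.

The age $s_0$ of $v_0$ is exponential with rate $\alpha$. The increments $s_j-s_{j-1}$ of the ages of $v_1,v_2,\dots$ are exponential, with rate $1$ in case 5) and rate $\beta$ in case 6). In case 6) we also take weights $W_j$ with the Gamma law of shape $\beta+1$. All these variables are independent.

Given the ages and weights, $T_0,B_1,B_2,\dots$ are independent, and $T_0$ is distributed as $G_{s_0}$. The forest $B_j$ consists of independent trees $G_{s_j-s}$, where $s$ runs over a Poisson process on $[0,s_j]$. Its intensity is $ds$ in case 5) and $W_je^s\,ds$ in case 6).

In case 6) we have used the fact that the birth times of an individual form a Poisson process of intensity $We^s\,ds$, where $W$ has the Gamma law of shape $\beta$. The Palm law that governs the ancestors replaces $W$ by its size-biased version.

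\begin{tm}\label{growth}
For the models 5) and 6), $\operatorname{supp}\mu_c=\R$.
\end{tm}

\begin{proof}
We condition on the ages and weights. Then $\E|B_j|$ is at most $e^{s_j}$ in case 5) and at most $W_je^{\alpha s_j}/\beta$ in case 6). Almost surely, $s_j/j$ tends to a positive constant and $|\ln W_j|=o(j)$. So there is a non-random $b>0$ such that almost surely
\begin{equation}\label{size}
\E|B_j|\le e^{bj}\qquad\text{for all large }j.
\end{equation}

The variable $\lambda-Y_j(\lambda)$ is compound Poisson. Let $\Pi_{j,\lambda}$ be its L\'evy measure. Fix a transcendental number $\lambda_0$ and $K>0$. We claim that for every sufficiently short non-random open interval $I\ni\lambda_0$, almost surely
\begin{equation}\label{levy}
\inf_{\lambda\in I}\int\min\{1,x^2\}\,\Pi_{j,\lambda}(dx)\ge K\qquad\text{for all large }j.
\end{equation}

In case 6), the number of one-vertex components of $B_j$ is Poisson with mean
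\[
W_j\int_0^{s_j}e^se^{-\beta(s_j-s)}\,ds\to\infty.
\]
Each of them contributes a jump $1/\lambda$, and (\ref{levy}) follows.

In case 5), put $X_t=1/g_{G_t}(\lambda_0)$ and $u(t)=\E(1+X_t^2)^{-1}$. Since $\lambda_0$ is transcendental, $X_t$ is finite and non-zero. We first show that
\begin{equation}\label{div}
\int_0^\infty u(t)\,dt=\infty.
\end{equation}
Suppose that the integral is finite. By (\ref{schur}), $X_t-\lambda_0$ is compound Poisson with L\'evy measure $\int_0^t\PP\{-1/X_s\in\cdot\,\}\,ds$. Put
\[
\tau(x)=\frac x{1+x^2},\qquad m(t)=-\int_0^t\E\tau(X_s)\,ds.
\]
For $y=-1/x$ we have $\tau(y)=-\tau(x)$ and $y^2/(1+y^2)=1/(1+x^2)$. So, by the L\'evy--Khintchine formula, $X_t-m(t)$ converges in distribution as $t\to\infty$. In particular, there is $L$ such that $|X_t-m(t)|\le L$ with probability at least $1/2$ for all large $t$.

If $|m|$ exceeds a constant depending on $L$, then $-2m\tau(X_t)\le-1$ on this event. On its complement we use $-2m\tau(X_t)\le1+m^2(1+X_t^2)^{-1}$. Therefore
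\[
(m^2)'=-2m\,\E\tau(X_t)\le m^2u(t)
\]
whenever $t$ and $|m(t)|$ are large. By Gronwall's inequality, $m$ is bounded. But then $u$ is bounded away from zero for large $t$, which is a contradiction. This proves (\ref{div}).

By (\ref{div}), there are $t_0$ and a finite family ${\cal F}$ of rooted trees such that
\[
\sum_{T\in{\cal F}}\min\{1,g_T(\lambda)^2\}\int_0^{t_0}\PP\{G_t=T\}\,dt>K
\]
at $\lambda=\lambda_0$. By continuity the same holds near $\lambda_0$. This gives (\ref{levy}) as soon as $s_j\ge t_0$.\medskip

By (\ref{levy}) and (\ref{KRP}), $\cQ(Y_j)\le cK^{-1/2}$ for all $\lambda\in I$ and all large $j$. Choose $K$ large in terms of $b$. Part {\bf 1} of Lemma \ref{gap} then gives $Q_j=O(e^{-(b+1)j})$. Together with (\ref{size}), this yields (\ref{cond}).

Take $k$ with $I\subset(-2\sqrt k,2\sqrt k)$, and let $\Lambda$ be the set of atoms of $\mu$. For every $M$, the event $T_0=T^{(k,M)}$ has positive conditional probability. So Theorem \ref{main} shows that the conditional expectation of $\nu_o(I\setminus\Lambda)$ is almost surely positive. Hence $\mu_c(I)>0$. Since transcendental numbers are dense, the theorem follows.
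\end{proof}

\section{Appendix}

The next lemma bounds the probability that a random continued fraction takes a prescribed value. The mechanism, that translations and inversion cannot both nearly preserve a distribution, is familiar from the work of Furstenberg \cite{Fu}. The product of two convolutions and an inversion used below is a counting measure analogue of the operator of Kunz and Souillard \cite{KS}. We need constants that do not depend on any moments, so we give a direct proof.

\begin{lem}\label{gap}
Let $Y_1,Y_2,\dots$ be independent real random variables, each taking countably many values, and let $F_j(x)=1/(Y_j-x)$. There are numbers $\theta_i\in[0,1]$ such that
\begin{equation}\label{prod}
\PP\{F_j\circ\dots\circ F_1(x)=y\}\le\prod_{1\le i\le j/2}\theta_i,\qquad x,y\in\widehat\R,
\end{equation}
and the following statements hold.

{\bf 1}. If $\cQ(Y_{2i-1})\le q$ and $\cQ(Y_{2i})\le q$, then $\theta_i\le2\sqrt q$.

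{\bf 2}. Suppose that each of $Y_{2i-1}$, $Y_{2i}$ has two values at distance at least $\ep$, both taken with probability at least $\ep$. Then $\theta_i\le\theta$, where $\theta<1$ depends only on $\ep>0$.
\end{lem}

\begin{proof}
We work in the space $\ell_2(\widehat\R)$ with the counting measure. Put
\[
(J\phi)(x)=\phi(1/x),\qquad (C_j\phi)(x)=\E\phi(Y_j-x).
\]
The operator $J$ is unitary. The operator $C_j$ is an average of unitary involutions, so it is a self-adjoint contraction. The left-hand side of (\ref{prod}) equals $(C_1JC_2J\cdots C_jJ\delta_y)(x)$. Hence (\ref{prod}) holds with $\theta_i=\|CJC'\|$, where $C=C_{2i-1}$ and $C'=C_{2i}$.\medskip

{\bf 1}. Let $\chi$ be multiplication by the indicator of $[-1,1]$. The matrix of $\chi C$ has row sums at most $1$ and column sums at most $q$. By the Schur test, $\|C\chi\|=\|\chi C\|\le\sqrt q$, and likewise for $C'$. Inversion maps the complement of $[-1,1]$ into $[-1,1]$. Therefore
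\[
CJC'=CJ\chi C'+C\chi J(1-\chi)C',
\]
and $\theta_i\le2\sqrt q$.\medskip

{\bf 2}. We have $(C^{2N}\phi)(x)=\E\phi(x+Z)$, where $Z$ is an alternating sum of $2N$ independent copies of $Y_{2i-1}$. By (\ref{KR}), $\cQ(Z)\le c(\ep)N^{-1/2}$. The same applies to $C'$. So the argument of part {\bf 1} gives $N=N(\ep)$ such that
\begin{equation}\label{half}
\|C^{2N}J(C')^{2N}\|\le\frac12.
\end{equation}

Let $\|\phi\|=1$ and $\|CJC'\phi\|=1-\eta$. Put $\psi=C'\phi$. Then
\[
1-\eta\le\|\psi\|\le1,\qquad \|C'\psi\|\ge(C'\psi,\phi)=\|\psi\|^2\ge(1-\eta)^2.
\]
Every self-adjoint contraction $S$ satisfies $\|v-S^2v\|^2\le\|v\|^2-\|Sv\|^2$. Hence
\[
\|\psi-(C')^2\psi\|\le2\sqrt\eta,\qquad \|J\psi-C^2J\psi\|\le2\sqrt\eta.
\]
Telescoping gives $\|J\psi-C^{2N}J(C')^{2N}\psi\|\le4N\sqrt\eta$. With (\ref{half}), this yields
\[
1-\eta\le\frac12+4N\sqrt\eta.
\]
Thus $\eta\ge(10N)^{-2}$, and we can take $\theta=1-(10N)^{-2}$.
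\end{proof}

\end{document}
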